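\documentclass[a4paper,oneside]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[english]{babel}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\sol}{\mathrm{Sol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{nota}{Notation}[section]

\begin{document}

\title{Which connected sums are real components\\ of uniruled threefolds?}
\author{Claude}
\date{Autonomous unpublished manuscript}
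\maketitle

\begin{abstract}
Consider a smooth real projective uniruled threefold with orientable real locus. We prove that a real component which has an aspherical prime summand is the connected sum of one Seifert manifold with copies of $\RP^3$ and $S^2\times S^1$. Hence all prime summands of all components are Seifert fibered, and the finitely many exceptions allowed by Koll\'ar's classification are connected sums of spherical manifolds. We also show that exceptions do exist: the connected sum of two copies of $S^3/Q_8$ is the real locus of a rationally connected threefold. The obstruction comes from holomorphic discs in Fano threefolds with terminal singularities.
\end{abstract}

\section*{Introduction}

The real locus of a variety covered by rational curves cannot be arbitrary. For surfaces this goes back to Comessatti \cite{com}: an orientable component is a sphere or a torus. For threefolds, Koll\'ar ran the minimal model program (MMP) over $\R$ \cite{koII,koIII,koIV} and reached the following description \cite[Theorem~6.6]{koT}. Let $W$ be a smooth real projective uniruled threefold with orientable real locus. Up to connected sums with $\RP^3$ and $S^2\times S^1$, a component of $W(\R)$ is a Seifert manifold, a connected sum of lens spaces, a $\sol$ manifold, or one of finitely many possible exceptions.

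The first three families come from conic bundles and Del Pezzo fibrations. Huisman and Mangolte realized the first two \cite{hm1,hm2}, and Mangolte and Welschinger showed that these fibrations never produce the third \cite{MW}. The exceptions come from Fano threefolds with terminal singularities. They are finite in number because these varieties form a bounded family, which tells nothing about their topology. As far as we know, it has remained open whether there is any exception, and whether one of them may have a hyperbolic or a $\sol$ summand; see \cite{Kin} for a recent account.

Symplectic geometry has so far excluded some manifolds as whole components. Viterbo and Eliashberg treated hyperbolic manifolds \cite{Kh,EGH}. Mangolte and Welschinger treated $\sol$ torus bundles in smooth Fano threefolds, and singled out pairs of conjugate singular points as the obstacle to going further \cite[\S2.5]{MW}. Summands are another matter. No theorem on general Lagrangian submanifolds can exclude them, since $N\#(S^2\times S^1)$ has a Lagrangian embedding in $\C^3$ for every closed orientable three-manifold $N$ \cite{EEMS}.

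We answer both questions. Our main result, Theorem~\ref{thm.main}, states that \emph{every component of $W(\R)$ is either a connected sum of one Seifert manifold with copies of $\RP^3$ and $S^2\times S^1$, or a connected sum of spherical manifolds and copies of $S^2\times S^1$}. Here a spherical manifold is a quotient of $S^3$ by a finite group of isometries acting freely. In particular, every prime summand is Seifert fibered and the simplicial volume vanishes, as in Comessatti's theorem. On the other hand, one cannot replace spherical manifolds by lens spaces: \emph{there is a rationally connected threefold whose real locus is a connected sum of two copies of $S^3/Q_8$}, where $Q_8$ is the quaternion group (Theorem~\ref{thm.example}). So the list of exceptions is not empty.

Several ingredients of the proof are borrowed. Jovinelly, Lehmann and Riedl recently found free rational curves in the smooth locus of every terminal Fano threefold \cite{JLR}. Smoothing the real singular points symplectically is suggested in \cite[\S2.5]{MW}. Local tangency conditions are due to Cieliebak and Mohnke \cite{CM}. The link between discs of Maslov index two and centralizers of finite index is Fukaya's \cite{Fuk}; see also \cite{Irie}, and \cite{Da,EK} for monotone Lagrangian submanifolds. We were guided by Tonkonog's formula \cite{Ton}, which expresses descendant invariants of a smooth Fano manifold through the discs of Maslov index two bounded by a monotone torus. We replace such a formula by a vanishing theorem in the \v{C}ech cohomology of a compact space of discs. This requires no virtual class, and no gluing at boundary nodes or at singular points.

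The first part of the paper is algebraic. It contains the example and the facts we need on singular Fano threefolds. The second part is symplectic and proves the main result.

\section{Real Fano threefolds}

\subsection{A connected sum of two quaternionic manifolds}

\begin{thm}\label{thm.example}
There is a smooth real projective rationally connected threefold whose real locus is the connected sum of two oppositely oriented copies of $S^3/Q_8$.
\end{thm}

\begin{proof}
Let $V\subset\PP(1,1,1,1,1,2)$ be given by
$$
q_1^2+q_2^2+q_3^2+q_4^2=q_0^2\;,\qquad w^2=\tfrac34\,q_0^4-(q_1^4+q_2^4+q_3^4+q_4^4)\;.
$$
It is a double cover of a smooth quadric, branched along a quartic section. The vector $q=(q_1,\dots,q_4)$ does not vanish on $V$. At a singular point of the branch surface, the nonzero numbers among $q_1^2,\dots,q_4^2$ would all be equal. If there were $k$ of them, the equations would give $k=\frac34k^2$, which is impossible. So $V$ is smooth. Its anticanonical bundle is $\mathcal O(1)$, hence $V$ is Fano and rationally connected \cite[V.2.13]{koRC}.

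View $q$ as a quaternion with complex coefficients. The group $Q_8$ acts on it by left multiplication, that is by signed permutations. It thus acts on $V$, fixing $q_0$ and $w$. A real point of $V/Q_8$ is the orbit of a point $p$ such that $\bar p=gp$ for some $g\in Q_8$. Then $\bar q=\lambda gq$ for some $\lambda\in\C^*$, whence $q=|\lambda|^2g^2q$ and $g=\pm1$. We can therefore rescale $q$ to be real. The first equation shows that $q_0$ is then real and nonzero, so that $\lambda=1$ and $g=1$. Hence the real points of $V/Q_8$ are the images of those of $V$, and the latter have trivial stabilizers. A real resolution of the singularities of $V/Q_8$ is thus a rationally connected threefold with real locus $V(\R)/Q_8$.

The critical values of $\sum q_i^4$ on the unit sphere $S^3$ are $1,\frac12,\frac13,\frac14$. The value $1$ is taken at eight nondegenerate maxima, the elements of $Q_8$. So $\{\sum q_i^4>\frac34\}$ consists of eight balls, which $Q_8$ permutes simply transitively. Now $V(\R)$ is the double of the complement of these balls. Its quotient is the double of the complement of one ball in $S^3/Q_8$.
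\end{proof}

\subsection{Real singular points}

We use the following form of the real MMP, see \cite[Theorems~1.2, 1.8 and 1.10]{koII}. The topological normalization of a real locus with isolated singularities is obtained by separating the sheets through each singular point.

\begin{thm}[Koll\'ar]\label{thm.mmp}
Let $W$ be a smooth real projective threefold with orientable real locus, and let $W\dashrightarrow X$ be the result of the MMP over $\R$.
\begin{enumerate}
\item This map is regular along $W(\R)$.
\item Every real singular point of $X$ is real analytically equivalent either to $x^2+y^2+g(z,t)=0$, where $g$ is not negative on a whole punctured neighborhood of the origin, or to
$x^2+y^3+(z^2+t^2)^2+yg_{\geq4}(z,t)+g_{\geq6}(z,t)=0$.
\item Once its isolated points are discarded, the topological normalization of $X(\R)$ is a closed three-manifold. One gets $W(\R)$ from it by connected sums between its components and with copies of $\RP^3$ and $S^2\times S^1$. These operations take place over points of $X(\R)$, so that two components are summed only if they lie over the same connected component of $X(\R)$.
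\end{enumerate}
\end{thm}

The real link of a point of the second kind is a single sphere. Indeed, the quasihomogeneous part $x^2+y^3+(z^2+t^2)^2$ has an isolated real singularity, and its real zero set is a graph over the $(x,z,t)$-space.

\begin{dfn}\label{dfn.smoothing}
Let $X\subset\PP^r$ be a real threefold whose real singular points are isolated hypersurface singularities. Near such a point $P$, write $X=\{G_P=0\}$ in a Milnor ball $B_P\subset\C^4$, embedded in $\PP^r$ by a real holomorphic map. A \emph{real smoothing} of $X$ is the choice, for each $P$, of a sequence of real holomorphic functions $G_{P,\nu}\to G_P$ on $B_P$ having $0$ as a regular value. We denote by $X_\nu\subset\PP^r$ the space obtained by replacing $G_P$ with $G_P+\chi\,(G_{P,\nu}-G_P)$, where $\chi$ is a fixed radial cutoff function equal to $1$ near $P$.
\end{dfn}

For $\nu$ large, $X_\nu$ is a symplectic submanifold of $\PP^r$ away from the nonreal singular points of $X$. It is invariant under conjugation, and $X_\nu(\R)=X_\nu\cap\RP^r$ is a closed Lagrangian submanifold. If $X$ has no real singular point, then $X_\nu=X$.

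\begin{lem}\label{lem.smoothing}
Let $X$ be as in Theorem~\ref{thm.mmp}. Let $N_1,\dots,N_s$ be the three-dimensional components of the topological normalization which lie over one connected component of $X(\R)$. There is a real smoothing such that $X_\nu(\R)$ has a component which contains the $N_i$ outside the balls $B_P$, and which is a connected sum of $N_1,\dots,N_s$, with some orientations, and of an orientable manifold.
\end{lem}

\begin{proof}
The $N_i$ are orientable, being summands of components of $W(\R)$. At a point whose real link is empty or connected, add a small constant to $G_P$. Real hypersurfaces of a ball are orientable, so this can only create new components and add an orientable summand to some $N_i$.

The other points have an equation $x^2+y^2+g(z,t)=0$. The real locus of such an equation is the product of $\{g\leq0\}$ with a circle, the circles over $\{g=0\}$ being collapsed. Write $g=g_1g_2$, where $g_1$ collects the real branches and $g_2\geq0$ the pairs of conjugate ones. By \cite{AC,GZ}, there are arbitrarily small real deformations $g_1'$ of $g_1$ whose real zero set is a connected union of immersed arcs with transverse double points. By connectedness, each region of $\{g_1'<0\}$ is a disc which meets the boundary circle in at most one arc, and $\{g_1'\leq0\}$ is connected.

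By adding to $g_1'$ a small polynomial with prescribed signs at the double points, we can decide at each of them whether the two negative corners get separated or joined. We then multiply by $g_2+\eta$, with $\eta>0$ small, and add a generic tiny constant. This does not alter the real picture and makes the complex hypersurface smooth.

If all corners are separated, the sheets through $P$ are pulled apart and some three-spheres appear. Joining two corners adds a tube $S^2\times[0,1]$. Consider the graph whose vertices are the $N_i$ and these spheres, and whose edges are the double points, for all $P$ together. It is connected. It suffices to join the corners along the edges of a spanning tree and to separate all the others.
\end{proof}

\subsection{Rational curves through a general point}\label{subsec.curves}

In this paragraph, $X$ is a real terminal Fano threefold: it is projective, it has terminal and hence isolated singularities, and $-K_X$ is ample. Degrees are taken with respect to $-K_X$. The following is proved in \cite[\S4]{JLR}; see \cite{Xu} for an extension to all klt Fano varieties.

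\begin{thm}[Jovinelly, Lehmann, Riedl]\label{thm.jlr}
The smooth locus of a complex terminal Fano threefold contains a free rational curve.
\end{thm}

Let $d\geq2$ be the least degree of a free rational curve in the smooth locus of $X$. Let $\widetilde X\to X$ be a log resolution which is an isomorphism over this locus. A nonconstant map $u\colon\PP^1\to X$ has a lift $\tilde u$, and we set $c(u)=-K_{\widetilde X}\cdot\tilde u$. All discrepancies being positive, $c(u)\leq\deg u$, with equality if and only if $u$ avoids the singular points.

We consider pairs $(x,h)$, where $x$ is a smooth point of $X$ and $h$ is a holomorphic germ at $x$ with $h(x)=0$ and $\mathrm dh(x)\neq0$. Their $d$-jets form a smooth irreducible variety $\mathcal H$. If $u(0)=x$, we write $\ord(u)$ for the order of $h\circ u$ at $0$.

\begin{lem}\label{lem.contact}
For a very general pair $(x,h)$, every nonconstant map $u\colon(\PP^1,0)\to(X,x)$ of degree at most $d$ has a free lift and satisfies $\ord(u)\leq c(u)-1$.
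\end{lem}

\begin{proof}
Rational curves through a very general point of $\widetilde X$ are free \cite[II.3.11]{koRC}. Suppose that, for some $c\leq d$, the triples $(u,x,h)$ with $c(u)=c$ and $\ord(u)\geq c$ dominate $\mathcal H$. By generic smoothness, there is a smooth family of such triples, submersive over $\mathcal H$, along which $\tilde u$ is free and has constant multiplicity $m$ at $0$. Fix one of its members.

The section $\zeta=\mathrm d\tilde u(z^2\partial_z)$ of $\tilde u^*T\widetilde X$ vanishes to order exactly $m+1$ at $0$. Freeness then gives $c\geq m+1$. We can therefore choose coordinates $(h,h_2,h_3)$ at $x$ such that $h_2\circ u$ has order $m$ and $h_3\circ u$ has a larger order. Let $s=km$ be the largest multiple of $m$ smaller than $c$.

First deform $h$ into $h+\varepsilon h_2^k$, keeping $x$ fixed. Lifting this deformation to our family gives a section $\xi$ of $\tilde u^*T\widetilde X$ which vanishes to order at least $m$ and satisfies $\mathrm dh(\xi)+(h_2\circ u)^k=O(z^c)$. Next move $x$ along the $h_3$-axis, keeping $h$ fixed. We get a section $\xi'$ with $\xi'(0)=\partial/\partial h_3$ and $\mathrm dh(\xi')=O(z^c)$. The orders at $0$ of the coordinates of these three sections are
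$$
\begin{array}{c|ccc}
 & h & h_2 & h_3\\ \hline
\xi & s & \geq m & \geq m\\
\zeta & \geq c+1 & m+1 & \geq m+2\\
\xi' & \geq c & \geq 1 & 0
\end{array}
$$
So $\xi\wedge\zeta\wedge\xi'$ is a nonzero section of a line bundle of degree $c$ which vanishes to order $s+m+1>c$. This is absurd.
\end{proof}

Let $T$ be a nonconstant stable map of genus zero with one marked point, mapped to $x$. If this point lies on a nonconstant component, we call that component the \emph{branch} of $T$. Otherwise, the branches are the nonconstant components adjacent to the maximal constant subtree which carries the marked point. Each branch has a distinguished point mapped to $x$, and we denote by $\ord(T)$ the sum of the orders of the branches at these points. This is the total winding number of $h$ along small circles around them. By the argument principle, $\ord$ is upper semicontinuous for Gromov convergence.

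Let $F$ be the set of pointed maps $u\colon(\PP^1,0)\to(X,x)$, up to reparametrization, which lie in the smooth locus, have degree $d$ and satisfy $\ord(u)=d-1$. For $x$ very general they are free, and birational onto their images by minimality of $d$.

\begin{prop}\label{prop.curves}
Let $O$ be a nonempty open set of smooth points of $X(\R)$. There is a real pair $(x,h)$, with $x\in O$, such that:
\begin{enumerate}
\item If $\ell\leq d$ is an integer and $T$ has degree at most $\ell$, then $\ord(T)\leq\ell-2$, unless $\ell=d$ and $T\in F$.
\item The set $F$ is finite and nonempty.
\end{enumerate}
\end{prop}

\begin{proof}
Countably many proper subvarieties of $\mathcal H$ cannot cover its real points over $O$. So it is enough to treat very general complex pairs.

By Lemma~\ref{lem.contact}, $\ord(T)\leq\sum(c(u_i)-1)$, the sum running over the branches. If $\ord(T)\geq\ell-1$, there is a single branch $u$, and $c(u)=\deg u=\ell$. Then $T=u$ is a free curve in the smooth locus, so that $\ell=d$ and $T\in F$.

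It follows, by semicontinuity, that $F$ is closed in the projective moduli space of stable maps. Suppose that it contains a complete curve. Over the normalization of this curve we get a ruled surface, mapped onto a surface of $X$, whose marked section is contracted to $x$. This section has negative self-intersection. But the leading coefficient of $h\circ u$ trivializes the $(d-1)$-st power of its conormal bundle. Hence $F$ is finite.

Finally, take a general free curve $u$ of degree $d$ in the smooth locus. It is not a multiple cover, hence it is an immersion \cite[II.3.14]{koRC}. Its normal bundle is $\mathcal O(a)\oplus\mathcal O(b)$ with $a,b\geq0$ and $a+b=d-2$. Choose $h$ vanishing on the germ of $u$ at $0$, such that $\mathrm dh$ is the linear form $(1,z^a)$ on the normal bundle. Then $\xi\mapsto\mathrm dh(\xi)$ maps the normal fields vanishing at $0$ isomorphically onto $\langle z,\dots,z^{d-2}\rangle$. By the implicit function theorem, every nearby pair $(x,h)$ admits a deformation of $u$ of order at least $d-1$. So $F\neq\emptyset$ for a very general pair.
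\end{proof}

\section{Aspherical summands of real loci}

\subsection{Statement of the results}

By geometrization, a closed orientable prime three-manifold is spherical, aspherical or diffeomorphic to $S^2\times S^1$. We refer to \cite{AFW} for this and for the other standard facts on three-manifolds used below.

\begin{thm}\label{thm.main}
Let $W$ be a smooth real projective uniruled threefold with orientable real locus, and let $M$ be a connected component of $W(\R)$. If $M$ has an aspherical prime summand $N$, then $N$ is Seifert fibered and
$$
M\cong N\;\#\;a\,\RP^3\;\#\;b\,(S^2\times S^1)
$$
for some $a,b\geq0$. Otherwise, $M$ is a connected sum of spherical manifolds and copies of $S^2\times S^1$.
\end{thm}

Conversely, every orientable manifold of the first kind is a real component of a uniruled threefold \cite{hm1,hm2}.

\begin{cor}
Every prime summand of $M$ is Seifert fibered, and at most one is aspherical. In particular, $M$ has no hyperbolic or $\sol$ summand, and its simplicial volume vanishes. \qed
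\end{cor}

Call \emph{exception} a manifold which is neither Seifert fibered nor a connected sum of lens spaces, and which is obtained from such a component $M$ by deleting its summands $\RP^3$ and $S^2\times S^1$. Theorems~\ref{thm.example} and~\ref{thm.main}, together with the finiteness in \cite[Theorem~6.6]{koT}, give the following.

\begin{cor}
The exceptions form a nonempty finite set of connected sums of spherical manifolds. \qed
\end{cor}

Theorem~\ref{thm.main} rests on a sharper statement for Fano threefolds.

\begin{thm}\label{thm.fano}
Let $X$ be a real terminal Fano threefold, embedded by a multiple of $-K_X$, whose real singular points are hypersurface singularities. Let $(X_\nu)$ be a real smoothing, and let $L_\nu$ be the component of $X_\nu(\R)$ which contains a given nonempty connected open set $O\subset X(\R)$ disjoint from the balls $B_P$. For $\nu$ large, if $L_\nu$ is orientable and has an aspherical prime summand, then $L_\nu$ is an aspherical Seifert manifold.
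\end{thm}

This applies in particular to each orientable real component of a smooth Fano threefold, whatever the other components are.

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Assume that $M$ has an aspherical prime summand $N$. Since $W$ is uniruled, the MMP ends with a Mori fiber space $X\to S$.

Suppose that $\dim S>0$. By Theorem~\ref{thm.mmp}, the map $W\dashrightarrow S$ is regular along $W(\R)$, so we can make it a morphism without changing the real locus. By \cite[Theorem~1.1]{koIII} and \cite[Theorem~1.1]{koIV}, $M$ is obtained by adding summands $\RP^3$ and $S^2\times S^1$ to a Seifert manifold, to a connected sum of lens spaces or, when $S$ is a curve, to a $\sol$ manifold. The last case is excluded by \cite[Corollary~2.1]{MW} and the discussion following it. The second one has no aspherical summand.

Suppose now that $X$ is Fano. Let $N_1,\dots,N_s$ be the components of the topological normalization over the connected component of $X(\R)$ which contains the image of $M$. By Theorem~\ref{thm.mmp}, $M$ is a connected sum of some of the $N_i$ and of copies of $\RP^3$ and $S^2\times S^1$. So $N$ is a summand of, say, $N_1$. The manifold $L_\nu$ given by Lemma~\ref{lem.smoothing} is then an aspherical Seifert manifold by Theorem~\ref{thm.fano}. In particular it is prime. Hence $N=N_1=L_\nu$, and the other $N_i$ are spheres.
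\end{proof}

Here is the plan of the proof of Theorem~\ref{thm.fano}. We consider the $2d$-dimensional manifold of holomorphic discs of area $d$ which avoid the singular points and have contractible boundary on $L_\nu$. It carries the Euler class $e$ of the bundle of boundary circles, and a class $\tau$ of degree three coming from the aspherical summand. By Stokes' formula, the values of $\tau e^{d-2}$ on its ends add up to zero. Each curve of $F$ gives an end, along which the boundary shrinks to a point, and all these ends contribute with the same sign. Discs reach the singular points only in codimension two, because the discrepancies are positive. The last ends are those where discs break. We show that they contribute nothing unless $\pi_1(L_\nu)$ has a nontrivial finite conjugacy class.

\subsection{Almost-complex structures and stable discs}

\subsubsection{Almost-complex structures}

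\begin{nota}\label{nota}
The following data are fixed until \S\ref{subsec.proof}.
\begin{description}
\item[ ] $d,x,h,F$: as in \S\ref{subsec.curves} and Proposition~\ref{prop.curves}; they do not depend on $\nu$.
\item[ ] $(h,h_2,h_3)$: real holomorphic coordinates centered at $x$.
\item[ ] $Y\to X_\nu$: a real projective log resolution of the nonreal singular points.
\item[ ] $E=\bigcup E_i$: its exceptional divisor, with discrepancies $a_i>0$.
\item[ ] $L=L_\nu\subset Y\setminus E$: assumed oriented, and given a spin structure.
\item[ ] $\omega$: the pull-back to $Y$ of the Fubini--Study form, scaled so that it represents $-K_X$ on $X$. Areas are measured with $\omega$.
\end{description}
\end{nota}

The form $\omega$ degenerates along $E$. It becomes symplectic after adding a small form, supported near $E$ and dual to a combination of the $E_i$. This does not change the area of discs disjoint from $E$, so Gromov compactness applies to them.

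We have $c_1(Y)=[\omega]-\sum a_i[E_i]$. Indeed, this holds outside the balls $B_P$, both sides vanish inside, and the links are simply connected. Doubling a class $\beta\in H_2(Y,L)$ by conjugation, we get for its Maslov index
\begin{equation}\label{eq.maslov}
\tfrac12\mu(\beta)=\omega(\beta)-\sum a_i\,E_i\cdot\beta\;.
\end{equation}
This number is an integer, since $L$ is orientable.

We choose on $Y$ an almost-complex structure $J=J_\nu$ which is the given complex structure near $E$ and near $x$. We take it to be induced by an almost-complex structure of $\PP^r$ which preserves $X_\nu$ and tends to the standard one as $\nu\to\infty$. Every nonconstant disc, and every nonconstant sphere not contained in $E$, leaves the region where $J$ is prescribed. A generic choice therefore has the following properties, see \cite[Chapters~3 and~6]{MS} and \cite{Laz}.
\begin{enumerate}
\item[(a)] Simple discs with boundary on $L$, and simple spheres not contained in $E$, are regular. Their moduli spaces have dimensions $\mu$ and $2c_1$ respectively.
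\item[(b)] The evaluation map of these spheres is transverse to $L$ and, outside $E$, to the evaluation map of simple discs at an interior point.
\item[(c)] Every nonconstant disc is of the form $v\circ\phi$, where $v$ is a simple disc and $\phi$ a finite Blaschke product.
\end{enumerate}

Let $\mathcal S$ be the moduli space of simple spheres of area $d$ in $Y\setminus E$, with one marked point mapped to $L$. It is an oriented manifold of dimension $2d-1$. If $S\in\mathcal S$ is parametrized with marked point $0$ and $S(0)$ is close to $x$, write $h\circ S=\sum\kappa_jz^j$ and set, in our coordinates,
$$
\Phi(S)=\bigl(S(0),\kappa_1,\dots,\kappa_{d-2}\bigr)\in\R^3\times\C^{d-2}\;.
$$

\begin{lem}\label{lem.persist}
For $\nu$ large, there are disjoint closed balls $V_C\subset\mathcal S$, indexed by $C\in F$ and equipped with continuous choices of parametrizations, such that:
\begin{enumerate}
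\item The map $\Phi$ does not vanish on $\partial V_C$ and has positive degree on $V_C$.
\item Let $\ell\leq d$ be an integer, and let $T$ be a nonconstant stable $J$-holomorphic map of genus zero, marked at $x$, of area at most $\ell$. Then $\ord(T)\leq\ell-2$, unless $\ell=d$ and $T$ is interior to some $V_C$.
\end{enumerate}
\end{lem}

\begin{proof}
Work first in $X$. Each $C\in F$ is free, so that near $C$ the space of spheres marked on $X(\R)$ fibers over $X(\R)$, with complex fibers of dimension $d-2$. On the fiber over $x$, the holomorphic map $(\kappa_1,\dots,\kappa_{d-2})$ has an isolated zero at $C$. Hence $\Phi$ has positive degree on a small ball around $C$. Since $C$ is regular and avoids the singular points, this ball and this degree persist for $\nu$ large.

Suppose that the second assertion fails for infinitely many $\nu$. Project the corresponding curves to $\PP^r$. A subsequence converges to a stable map to $X$ of degree at most $\ell$ and order at least $\ell-1$. By Proposition~\ref{prop.curves}, $\ell=d$ and the limit is some $C\in F$. The curves then eventually avoid $E$ and lie in the interior of $V_C$, a contradiction.
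\end{proof}

From now on, we fix such a $\nu$.

\subsubsection{Stable discs}

Let $\cM$ be the moduli space of unparametrized simple discs of area $d$ in $Y\setminus E$ whose boundary is contractible in $L$. By (\ref{eq.maslov}), it is a manifold of dimension $2d$, and the spin structure orients it \cite[\S8.1]{FOOO}. Let $\overline\cM$ be its closure in the space of stable discs in $Y$, which is compact \cite{Fr}. A constant disc with a single tree of spheres attached is counted as stable.

\begin{dfn}
A \emph{tail} of a stable disc is a maximal tree of spheres; it is attached at an interior point of a disc component. A \emph{lobe} is a disc component together with its tails, provided the disc is nonconstant or has at least one tail.
\end{dfn}

The other disc components are constant and have at least three boundary nodes.

\begin{lem}\label{lem.lobes}
In a Gromov limit of discs disjoint from $E$, every point of a disc component which is mapped to $E$ carries a tail, and every tail $T$ has $c_1(T)\geq1$. The area of a lobe is a positive integer, equal to
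\begin{equation}\label{eq.lobe}
kj+\sum_T c_1(T)\;.
\end{equation}
Here $T$ runs over its tails, and its disc is a $k$-fold cover of a simple disc of Maslov index $2j\geq0$; we set $kj=0$ if the disc is constant.
\end{lem}

\begin{proof}
Let $w$ be an interior point of a disc component, and let $\iota_i\geq0$ be the local intersection number of this component with $E_i$ at $w$. The approximating discs miss $E$. So either all $\iota_i$ vanish and there is no tail at $w$, or there is a tail $T$ and $E_i\cdot T=-\iota_i$. In that case
\begin{equation}\label{eq.tail}
c_1(T)=\omega(T)+\sum a_i\iota_i\;.
\end{equation}
If $w$ is mapped to $E$, the second term is positive. If not, $T$ has a nonconstant component which is not contained in $E$, and the first term is positive. Hence the integer $c_1(T)$ is at least one.

We also see that a lobe has zero intersection with each $E_i$. Formula (\ref{eq.lobe}) now follows from (\ref{eq.maslov}) and (c), and $j\geq0$ by (a). The area is positive because a lobe has a nonconstant component which meets $L$.
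\end{proof}

If a tail with $c_1(T)=1$ is attached at a point $y\notin E$, then $\omega(T)=1$ by (\ref{eq.tail}). So $y$ lies on a simple sphere, not contained in $E$, with $c_1\leq1$. We call such a point $y$ \emph{special}. By (a) and (b), the special points of $L$ form a set of dimension at most one. By Lemma~\ref{lem.persist}, no tail of area one is attached at $x$.

Let $\cQ$ be the quotient of $\overline\cM$ obtained by remembering of each tail only its attaching point and the weight $c_1(T)$. This equivalence relation is closed. Indeed, given two convergent sequences of equivalent stable discs, regard their common disc part as a stable map marked at the attaching points, and extract a limit. The images in $\cQ$ of both limits are obtained from it by replacing each tail with a point, whose weight is the Chern number of the tail plus the weights of the marked points on it. So $\cQ$ is compact and metrizable. It contains $\cM$ as an open subset, and the following closed subsets:
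\begin{description}
\item[ ] $Z$: the constant discs with no boundary node and exactly one tail.
\item[ ] $\cB'$: the elements with at least two lobes.
\item[ ] $\cB''$: the closure of the set of $d$-fold covers of discs of Maslov index two in $Y\setminus E$.
\end{description}
We set $\cB=\cB'\cup\cB''$ and $\cQ^*=\cQ\setminus Z$.

\begin{lem}\label{lem.dim}
The covering dimension of $\cQ^*\setminus(\cM\cup\cB)$ is at most $2d-2$.
\end{lem}

\begin{proof}
An element of this set is a single disc with $m\geq0$ weighted points. There are countably many combinatorial types, each forming a $\sigma$-compact set. By the sum theorem of dimension theory, it suffices to count the parameters of each type.

If the disc is constant, then $2\leq m\leq d$ and there are at most $3+(2m-3)$ parameters. When $m=d$, all weights equal one and the image point is special, which removes two parameters.

Otherwise the disc is $v\circ\phi$, with $\deg\phi=k$ and $\mu(v)=2j$, and $kj+m\leq d$ by (\ref{eq.lobe}). Suppose that $v(t)\in E$ for some $t$. Then all points of $\phi^{-1}(t)$ are weighted. With their multiplicities, they determine $\phi$ up to one real parameter. We get at most $2j+2m+1-3\leq2d-2$ parameters.

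Suppose finally that $v$ misses $E$, so that $j\geq1$ by (\ref{eq.maslov}). There are at most
$$
2j+2(k-1)+2m=2(kj+m)-2(k-1)(j-1)
$$
parameters. This exceeds $2d-2$ only if all weights equal one and $(k-1)(j-1)=0$. If moreover $m=0$, the disc belongs to $\cM$ or to $\cB''$. If $m\geq1$, a weighted point is mapped to a special point, which by (b) removes two parameters.
\end{proof}

The only gluing we need is that of a regular sphere to a constant disc \cite[\S7.4.1]{FOOO}. For $\epsilon$ small, it gives disjoint embeddings
$$
V_C\times(0,\epsilon]\longrightarrow\cM\;,\qquad(S,t)\longmapsto u_{S,t}\;.
$$
The disc $u_{S,t}$ is defined on $\{|z|\geq t\}\subset\PP^1$ and converges uniformly to $S$ as $t\to0$. If $S$ is interior to $V_C$, every element of $\overline\cM$ with nonconstant boundary which is close to the constant disc with tail $S$ is obtained in this way. These embeddings all preserve, or all reverse, the orientation. Indeed, the orientation of $\cM$ is defined by precisely this degeneration into a constant disc and a sphere \cite[\S8.1]{FOOO}, and along a small loop the spin structure selects the constant trivialization of $TL$. We denote by $\cT\subset\cM$ the union of the open tubes $\operatorname{int}(V_C)\times(0,\epsilon)$.

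\subsection{Cohomology classes on the space of discs}

We now assume that $L$ has an aspherical prime summand $N$. Let $f\colon L\to N$ collapse the other summands. We choose it to be an orientation preserving diffeomorphism near $x$, with $f^{-1}(f(x))=\{x\}$. The group $\Gamma=\pi_1(N)$ is torsion free. Cohomology means \v{C}ech cohomology with rational coefficients.

\subsubsection{The classes $e$ and $\tau$}

Let $q\in\cQ$. Each disc component $u$ of $q$ carries the measure $u^*\omega+\sum\omega(T)\delta_w$, where the area $\omega(T)$ of the tail at $w$ is read from (\ref{eq.tail}). Sweep this measure onto the boundary by means of the harmonic measure. The boundary of each lobe gets a length element, whose total length is the area of the lobe. The other discs get length zero. The boundary of $q$ thus becomes a loop
$$
\gamma_q\colon\R/d\Z\longrightarrow L\;,
$$
well defined up to the choice of an origin.

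This loop depends continuously on $q$, and the times at which it crosses a node converge to such times in a limit. Indeed, no area is lost in Gromov convergence. Seen from one disc of the limit, the measures converge weakly to the measure of this disc plus an atom at each boundary node, whose mass is the area beyond the node. It remains to note that sweeping is weakly continuous on measures on the closed disc.

Let $\widehat\cQ$ be the space of elements of $\cQ$ with a choice of origin. The circle acts on it with quotient $\cQ$, and the stabilizers are finite over $\cQ^*$. We denote by $e\in H^2(\cQ^*)$ the Euler class of this action. An equivariant function $s\colon\widehat\cQ\to\C$ of weight $p\neq0$ defines a lift
$$
e(s)\in H^2(\cQ^*,\{s\neq0\})
$$
of $e$, namely $1/p$ times the pull-back of the equivariant Thom class of $\C$.

Embed $L$ in a Euclidean space, by the coordinates $(h,h_2,h_3,0,\dots,0)$ near $x$. For $q$ in a small closed neighborhood of $Z$, let $\av(q)\in L$ be the nearest point to the mean of $\gamma_q$. If $\av(q)=x$, then $h\circ\gamma_q$ has mean zero.

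The lifts of the contractible loops $f\circ\gamma_q$ to the universal covering $\widetilde N$ form a principal $\Gamma$-bundle over $\cQ$. As $\widetilde N$ is contractible, an equivariant map from this bundle to $\widetilde N$ which is given over a closed subset extends, uniquely up to relative homotopy. We thus get a classifying map $g\colon\cQ\to N$ equal to $f\circ\av$ near $Z$. We denote by
$$
\tau\in H^3(\cQ,\{g\neq f(x)\})
$$
the pull-back of the orientation class of $N$ at $f(x)$.

\subsubsection{Broken discs}

\begin{lem}\label{lem.euler}
There is a compact set $U'\subset\cB'$, whose elements have exactly $d$ disc components, each giving a lobe of area one, such that $e^{d-2}=0$ on $\cB'\setminus U'$.
\end{lem}

\begin{proof}
For $\hat q\in\widehat\cQ$ over $\cB'$, let $\Lambda(\hat q)$ be the nonempty set of numbers $\exp(2\pi it)$, where $t$ is a time at which the loop crosses a boundary node. Lobes have integral lengths. So each node between two lobes, and each maximal tree of discs which are not lobes, contributes a single number. Hence $\#\Lambda\leq d-1$, and equality forces $d$ lobes of area one and no other disc.

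Consider the set
$$
P(\hat q)=\Bigl\{s\in\C^{d-2}\;\Bigm|\;\operatorname{Re}\sum_{j=1}^{d-2}s_j\lambda^{j}>0\ \text{ for all }\lambda\in\Lambda(\hat q)\Bigr\}\;.
$$
It is convex and does not contain $0$. Since nodes persist in limits, the condition $s\in P(\hat q)$ is open in $(\hat q,s)$. So the set $U'\subset\cB'$ over which $P$ is empty is compact.

If $\#\Lambda\leq d-2$, the function $R(z)=\prod_{\lambda\in\Lambda}|z-\lambda|^2$ on the unit circle is a trigonometric polynomial of degree at most $d-2$, with positive mean $R_0$. Then $R_0-R$ has mean zero and is positive on $\Lambda$, so that $P\neq\emptyset$. Hence $\#\Lambda=d-1$ over $U'$.

Over $\cB'\setminus U'$, a partition of unity gives a continuous map $\hat q\mapsto s(\hat q)\in P(\hat q)$. After averaging over the circle, its coordinates are $d-2$ equivariant functions of nonzero weights without a common zero. Therefore $e^{d-2}=0$ there.
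\end{proof}

Set $U=U'\cup\cB''$. To each $q\in U$ we associate $d$ unordered loops $b_1,\dots,b_d$, oriented and unparametrized. If $q\in U'$, they are the boundaries of its lobes. If $q\in\cB''$, write $q=\lim v_n\circ\phi_n$. A subsequence of the $v_n$ converges to a single lobe of area one, with boundary $b$. Then $\gamma_q$ is the $d$-th iterate of $b$, and a lobe of $q$ of area $k$ has the $k$-th iterate of $b$ as its boundary. We take all $b_i$ equal to $b$. The two definitions agree on $U'\cap\cB''$ and are continuous for the Fr\'echet distance.

The set $B$ of all loops so obtained is compact. By (\ref{eq.lobe}), such a loop bounds a simple disc of Maslov index two, or is an iterate of the boundary of a rigid disc, or is constant at a special point other than $x$. So $B$ is a countable union of Lipschitz images of manifolds of dimension at most two, and $\dim B\leq2$. We also see that $g\neq f(x)$ on $U\cap Z$.

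\begin{prop}\label{prop.broken}
Assume that every nontrivial conjugacy class of $\pi_1(L)$ is infinite. Then $\tau$ vanishes in $H^3(U,U\cap\cN)$ for every sufficiently small closed neighborhood $\cN$ of $Z$.
\end{prop}

\begin{proof}
By continuity of \v{C}ech cohomology, it suffices to prove that $\tau$ vanishes in $H^3(U,U\cap Z)$. Write $U=U_0\sqcup U_1$, where $U_0$ is the open and closed subset on which all the loops $f\circ b_i$ are contractible. As $\Gamma$ is torsion free, $U_0$ contains $\cB''$, hence $U\cap Z$. We shall use twice that the quotient map by a finite group is injective in rational cohomology.

Let $\widetilde U_0$ be the space of elements of $U_0$ with an ordering of the loops $b_i$. Let $B_0\subset B$ consist of the loops which become contractible in $N$, and let $B_c\subset B_0$ consist of the constant ones. Lifts to $\widetilde N$ form a $\Gamma$-bundle over $B_0$, classified by a map $g_0\colon B_0\to N$ equal to $f$ on $B_c$. Over $\widetilde U_0$, lifting $f\circ\gamma_q$ amounts to lifting $f\circ b_1$. So $g(q)$ and $g_0(b_1)$ are homotopic, relatively to the part lying over $Z$. The pull-back of $\tau$ to $\widetilde U_0$ therefore comes from $H^3(B_0,B_c)$, which is zero since $\dim B\leq2$.

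Let $\widetilde U_1$ be the space of elements of $U_1\subset U'$ with an ordering of the lobes. These elements have no other disc component, so the dual tree and the free homotopy classes of the $b_i$ are locally constant. On an open and closed piece where they are constant, choose $i$ with $b_i$ noncontractible, and a node $n$ of the $i$-th lobe. The time at which $\gamma_q$ leaves this lobe through $n$ is a continuous choice of origin. So $g$ is homotopic on this piece to $f\circ ev_n$, where $ev_n$ is the evaluation at $n$.

Now $b_i$ is a loop based at $ev_n$. Hence $ev_n$ lifts to the covering of $L$ whose fiber over $y$ is the conjugacy class of $b_i$ in $\pi_1(L,y)$. This covering is a connected three-manifold, and it is noncompact by hypothesis. Its third cohomology group vanishes, and so does the pull-back of $\tau$.
\end{proof}

\subsubsection{Discs with small boundary}

Denote by $Z_m\subset\cQ$ the locally closed set of constant discs at $x$ with no boundary node and exactly $m$ tails. If $m\geq2$, each tail has an integral area smaller than $d$, which is at least $3$ by Lemma~\ref{lem.persist}. So $Z_m$ is empty for $m\geq d$.

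\begin{lem}\label{lem.zeros}
Let $q_n\in\cQ\setminus\cT$ have nonconstant boundaries and converge to a point of $Z_m$, with $m\geq1$. Then $h\circ\gamma_{q_n}$ has at most $2(d-2m)$ zeros for $n$ large.
\end{lem}

\begin{proof}
It suffices to prove this for a subsequence. We may thus assume that lifts of the $q_n$ converge in $\overline\cM$ to a constant disc with tails $T_1,\dots,T_m$, whose areas are integers adding up to $d$. Since $q_n\notin\cT$, no $T_i$ is interior to a ball $V_C$. Lemma~\ref{lem.persist} gives $\sum\ord(T_i)\leq d-2m$.

Draw a small circle around the distinguished point of each branch of each $T_i$, and transport these circles to the approximating curves. Let $u_n$ be the disc of $q_n$. Its boundary and some of these circles bound a planar domain, which $u_n$ maps into our chart. The function $h\circ u_n$ is holomorphic on this domain and real on the boundary of the disc. At least one of the circles occurs, since $u_n$ is not constant. Along them, the total winding number of $h\circ u_n$ is at most $\sum\ord(T_i)$. By Schwarz reflection and the argument principle, it has at most $2\sum\ord(T_i)$ zeros on the doubled domain.
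\end{proof}

We shall combine this with the Sturm--Hurwitz theorem: a continuous real function on the circle whose Fourier coefficients of orders $0,\dots,j-1$ vanish has at least $2j$ zeros.

\begin{prop}\label{prop.small}
There are equivariant functions $s_1,\dots,s_{d-2}$ of nonzero weights over $\cQ^*$ with the following properties. Set $K=\{g=f(x),\ s_1=\dots=s_{d-2}=0\}$ and
$$
\Theta=\tau\cup e(s_1)\cup\dots\cup e(s_{d-2})\in H^{2d-1}(\cQ^*,\cQ^*\setminus K)\;.
$$
\begin{enumerate}
\item $K\cap\cN\subset\cT$ for every sufficiently small neighborhood $\cN$ of $Z$.
\item For $t$ small, the values of $\Theta$ on the balls $V_C\times\{t\}$, $C\in F$, are nonzero and have the same sign.
\end{enumerate}
\end{prop}

\begin{proof}
Extend $h$ from a neighborhood of $x$ in $L$ to a real function on $L$. Let $\varphi_j$ be the $j$-th Fourier coefficient of $h\circ\gamma_q$. It is an equivariant function of weight $j$.

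Let $2\leq m\leq d-1$. On an element of $Z_m$, an ordered pair $(w,w')$ of weighted points defines a hyperbolic ray from $w$ through $w'$. It reaches the boundary at some time $t_{ww'}$. The product of the numbers $\exp(-2\pi i\,t_{ww'}/d)$ is a nowhere vanishing function of weight $m(m-1)$ over $Z_m$. By Lemma~\ref{lem.zeros}, $Z_m$ has an open neighborhood $O_m\subset\cQ^*$, disjoint from the closed tubes, in which $h\circ\gamma_q$ has at most $2(d-2m)$ zeros whenever $\gamma_q$ is nonconstant. By extension, averaging and cutoff, we get a function $\psi_m$ of weight $m(m-1)$ which vanishes outside $O_m$ and nowhere on $Z_m$. We set
$$
s_j=\varphi_j^{\,m(m-1)}+\psi_m^{\,j}\;,\qquad\text{where }m=d-j\;.
$$

Let $q\in\cQ^*\setminus\cT$ be close to $Z$ and satisfy $g(q)=f(x)$, that is $\av(q)=x$. If $\gamma_q$ is constant, then $q\in Z_m$ for some $m\geq2$, and $s_{d-m}=\psi_m^{d-m}$ does not vanish at $q$. If not, $h\circ\gamma_q$ has mean zero and, by Lemma~\ref{lem.zeros}, at most $2d-4$ zeros. So there is a least $j\leq d-2$ such that $\varphi_j\neq0$, and there are at least $2j$ zeros. With $m=d-j$, we have $2j>2(d-2m)$. Hence $q\notin O_m$, and $s_j$ does not vanish at $q$. This proves the first assertion.

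On $V_C\times\{t\}$, take the point $z=t$ as the origin. Since the $\psi_m$ vanish there, the value of $\Theta$ is the degree of $(\av,\varphi_1,\dots,\varphi_{d-2})$, divided by $(d-2)!$. Deform the parametrization of the boundary linearly into the one proportional to $-\arg z$, and compute the mean and the Fourier coefficients accordingly. For $t$ small, no zero appears on $\partial V_C\times\{t\}$ during this homotopy. Indeed, such a zero would be a small loop centered at $x$ on which $h$ vanishes at least $2d-2$ times, against Lemma~\ref{lem.zeros}.

For a fixed small $\rho$, write $h\circ u_{S,t}=\sum_{j\in\Z}\kappa_j(S,t)z^j$ on the annulus $t\leq|z|\leq\rho$. In the new parametrization, $\varphi_j$ is the conjugate of $t^j\kappa_j(S,t)$. As $t\to0$, the mean of the loop tends to $S(0)$, and $\kappa_j(S,t)$ tends to $\kappa_j(S)$ by Cauchy's formula on $|z|=\rho$. Our degree is thus $(-1)^{d}$ times the degree of $\Phi$ on $V_C$, which is positive by Lemma~\ref{lem.persist}.
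\end{proof}

\subsection{Proof of Theorem~\ref{thm.fano}}\label{subsec.proof}

Assume that $L$ has an aspherical prime summand $N$, and suppose that every nontrivial conjugacy class of $\pi_1(L)$ is infinite. Choose a closed neighborhood $\cN$ of $Z$, disjoint from $\cB'$ and small enough for Propositions~\ref{prop.broken} and~\ref{prop.small}. Consider the closed subsets $A_0\subset A_1\subset A_2$ of $\cQ^*$ defined by
$$
A_0=\cN\setminus(Z\cup\cT)\;,\qquad A_1=A_0\cup(\cB\setminus Z)\;,\qquad A_2=A_0\cup(\cQ^*\setminus\cM)\;.
$$
By Proposition~\ref{prop.small}, $\Theta$ defines a class in $H^{2d-1}(\cQ^*,A_0)$. We claim that its restriction to $(A_2,A_0)$ vanishes.

Its restriction to $H^{2d-1}(A_1,A_0)=H^{2d-1}_c(\cB\setminus\cN)$ is the product of $e^{d-2}$ with the class $\tau\in H^3(\cB,\cB\cap\cN)$. Note that $\cB\cap\cN=U\cap\cN$. By Proposition~\ref{prop.broken}, this class comes from $H^3(\cB,U)=H^3_c(\cB\setminus U)$. But $e^{d-2}=0$ on $\cB\setminus U$ by Lemma~\ref{lem.euler}, so the product is zero. The restriction of $\Theta$ to $(A_2,A_0)$ therefore comes from $H^{2d-1}(A_2,A_1)=H_c^{2d-1}(A_2\setminus A_1)$. This group vanishes by Lemma~\ref{lem.dim}, which proves the claim.

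So $\Theta$ lifts to $H^{2d-1}(\cQ^*,A_2)$. For $t$ small, the set
$$
\cM_t=\cQ^*\setminus\Bigl(A_2\cup\bigcup_{C\in F}V_C\times(0,t)\Bigr)\subset\cM
$$
is an oriented manifold of dimension $2d$, whose boundary is the union of the open balls $\operatorname{int}(V_C)\times\{t\}$. Its closure in $\cQ^*$ is compact and is obtained by adding points of $A_2$. Our lift thus gives a compactly supported class of degree $2d-1$ on $\cM_t$. Such a class takes the value zero on $\partial\cM_t$. This contradicts Proposition~\ref{prop.small}, since $F$ is not empty.

Hence some nontrivial element of $\pi_1(L)$ has a centralizer of finite index. In a free product $\Gamma*G$ with $G\neq1$, the centralizer of a nontrivial element is cyclic or conjugate into a factor. As $\Gamma$ is not virtually cyclic, such a centralizer has infinite index. By the Poincar\'e conjecture, we deduce that $L=N$. A finite covering of $L$ then has an infinite cyclic central subgroup in its fundamental group. This covering is Seifert fibered by \cite{CJ,Ga}, and so is $L$ by \cite{Sc}. \hfill\qed

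\subsection{Final remarks}

\begin{enumerate}
\item
We do not determine the finite list of exceptions. For a connected sum of spherical manifolds and copies of $S^2\times S^1$, the fundamental group has no rational cohomology in degree three, so the class $\tau$ is not available. Theorem~\ref{thm.example} shows that the difference between the two cases of Theorem~\ref{thm.main} is not due to the method.

\item
Orientability is needed in Theorem~\ref{thm.fano}. Consider a smooth double cover of $(\PP^1)^3$ branched along a divisor of degree $(2,2,2)$, whose real equation is close to $w^2=\frac52-\cos\theta_1-\cos\theta_2-\cos\theta_3$. It is a Fano threefold. The bundle $\mathcal O(1,1,1)$ is nontrivial on the real torus, so the real locus is obtained from a connected double cover of a punctured three-torus by identifying its two boundary spheres. This gives the connected sum of a three-torus with the nonorientable $S^2$-bundle over the circle. In our proof, orientability is what makes the areas of the lobes integers.
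\end{enumerate}

\begin{thebibliography}{99}

\bibitem{AC} N.~A'Campo. Le groupe de monodromie du d\'eploiement des singularit\'es isol\'ees de courbes planes I. \emph{Math. Ann.}, 213:1--32, 1975.

\bibitem{AFW} M.~Aschenbrenner, S.~Friedl, and H.~Wilton. \emph{3-manifold groups}. European Mathematical Society, 2015.

\bibitem{CJ} A.~Casson and D.~Jungreis. Convergence groups and Seifert fibered 3-manifolds. \emph{Invent. Math.}, 118:441--456, 1994.

\bibitem{CM} K.~Cieliebak and K.~Mohnke. Punctured holomorphic curves and Lagrangian embeddings. \emph{Invent. Math.}, 212:213--295, 2018.

\bibitem{com} A.~Comessatti. Sulla connessione delle superficie razionali reali. \emph{Ann. Mat. Pura Appl.}, 23:215--283, 1914.

\bibitem{Da} M.~Damian. Floer homology on the universal cover, Audin's conjecture and other constraints on Lagrangian submanifolds. \emph{Comment. Math. Helv.}, 87:433--462, 2012.

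\bibitem{EEMS} T.~Ekholm, Y.~Eliashberg, E.~Murphy, and I.~Smith. Constructing exact Lagrangian immersions with few double points. \emph{Geom. Funct. Anal.}, 23:1772--1803, 2013.

\bibitem{EGH} Y.~Eliashberg, A.~Givental, and H.~Hofer. Introduction to symplectic field theory. \emph{Geom. Funct. Anal.}, Special Volume, Part II:560--673, 2000.

\bibitem{EK} J.~D. Evans and J.~K\c{e}dra. Remarks on monotone Lagrangians in $\C^n$. \emph{Math. Res. Lett.}, 21:1241--1255, 2014.

\bibitem{Fr} U.~Frauenfelder. Gromov convergence of pseudoholomorphic disks. \emph{J. Fixed Point Theory Appl.}, 3:215--271, 2008.

\bibitem{Fuk} K.~Fukaya. Application of Floer homology of Lagrangian submanifolds to symplectic topology. In \emph{Morse theoretic methods in nonlinear analysis and in symplectic topology}, pages 231--276. Springer, 2006.

\bibitem{FOOO} K.~Fukaya, Y.-G. Oh, H.~Ohta, and K.~Ono. \emph{Lagrangian intersection Floer theory: anomaly and obstruction}. AMS and International Press, 2009.

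\bibitem{Ga} D.~Gabai. Convergence groups are Fuchsian groups. \emph{Ann. of Math.}, 136:447--510, 1992.

\bibitem{GZ} S.~M. Gusein-Zade. Dynkin diagrams for singularities of functions of two variables. \emph{Funct. Anal. Appl.}, 8:295--300, 1974.

\bibitem{hm2} J.~Huisman and F.~Mangolte. Every connected sum of lens spaces is a real component of a uniruled algebraic variety. \emph{Ann. Inst. Fourier}, 55:2475--2487, 2005.

\bibitem{hm1} J.~Huisman and F.~Mangolte. Every orientable Seifert 3-manifold is a real component of a uniruled algebraic variety. \emph{Topology}, 44:63--71, 2005.

\bibitem{Irie} K.~Irie. Chain level loop bracket and pseudo-holomorphic disks. \emph{J. Topol.}, 13:870--938, 2020.

\bibitem{JLR} E.~Jovinelly, B.~Lehmann, and E.~Riedl. Free curves and fundamental groups. \emph{Preprint arXiv:2510.27031}, 2025.

\bibitem{Kh} V.~Kharlamov. Vari\'et\'es de Fano r\'eelles (d'apr\`es C.~Viterbo). \emph{Ast\'erisque}, 276:189--206, 2002.

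\bibitem{Kin} G.~Kineider. Topology of some smooth real Fano threefolds arising from blow-ups along rational curves. \emph{Preprint arXiv:2611.21866}, 2026.

\bibitem{koRC} J.~Koll\'ar. \emph{Rational curves on algebraic varieties}. Springer, 1996.

\bibitem{koII} J.~Koll\'ar. Real algebraic threefolds. II. Minimal model program. \emph{J. Amer. Math. Soc.}, 12:33--83, 1999.

\bibitem{koIII} J.~Koll\'ar. Real algebraic threefolds. III. Conic bundles. \emph{J. Math. Sci. (New York)}, 94:996--1020, 1999.

\bibitem{koIV} J.~Koll\'ar. Real algebraic threefolds. IV. Del Pezzo fibrations. In \emph{Complex analysis and algebraic geometry}, pages 317--346. de Gruyter, 2000.

\bibitem{koT} J.~Koll\'ar. The topology of real and complex algebraic varieties. In \emph{Taniguchi Conference on Mathematics Nara '98}, volume~31 of \emph{Adv. Stud. Pure Math.}, pages 127--145. Math. Soc. Japan, 2001.

\bibitem{Laz} L.~Lazzarini. Relative frames on $J$-holomorphic curves. \emph{J. Fixed Point Theory Appl.}, 9:213--256, 2011.

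\bibitem{MW} F.~Mangolte and J.-Y. Welschinger. Do uniruled six-manifolds contain Sol Lagrangian submanifolds? \emph{Int. Math. Res. Not.}, 2012(7):1569--1602. Numbering as in arXiv:1001.2927.

\bibitem{MS} D.~McDuff and D.~Salamon. \emph{$J$-holomorphic curves and symplectic topology}. AMS, second edition, 2012.

\bibitem{Sc} P.~Scott. There are no fake Seifert fibre spaces with infinite $\pi_1$. \emph{Ann. of Math.}, 117:35--70, 1983.

\bibitem{Ton} D.~Tonkonog. String topology with gravitational descendants, and periods of Landau--Ginzburg potentials. \emph{Preprint arXiv:1801.06921}, 2018.

\bibitem{Xu} Z.~Xu. Free rational curves on singular Fano varieties. \emph{Preprint arXiv:2611.30137}, 2026.

\end{thebibliography}

\end{document}
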